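\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\QQ{\mathbb{Q}}
\def\SS{\mathbb{S}}\def\ZZ{\mathbb{Z}}\def\TT{\mathbb{T}}\def\II{\mathbb{I}}
\def\gg{\mathfrak{g}}\def\bb{\mathfrak{b}}\def\pic{\mathfrak{pic}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}
\def\KK{\mathsf{K}}\def\bG{\mathbf{G}}
\def\Gbar{\overline{\GG}}\def\Ebar{\overline{E}}
\def\Sdet{S^0\langle\det\rangle}
\def\GL{\mathrm{GL}}\def\TC{\mathrm{TC}}\def\THH{\mathrm{THH}}
\def\Hom{\mathrm{Hom}}\def\Map{\mathrm{Map}}\def\Gal{\mathrm{Gal}}
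\def\perf{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The Brown--Comenetz dual of the $K(n)$-local sphere]
{The Brown--Comenetz dual of the $K(n)$-local sphere at all heights and primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Brown--Comenetz dual $I_n$ of the $K(n)$-local sphere,
including its exotic factor, for every height $n$ and every prime $p$. It is
the twist of the $K(n)$-local sphere by $S^{\gg}\wedge S^{-M}$. Here $\gg$ is the
adjoint representation of the Morava stabilizer group, and $S^M$ is obtained by
applying the $p$-adic $J$-homomorphism to the Dieudonn\'e module of the formal
group. As an application we show that the exotic factor is trivial when $p>2n$.
\end{abstract}

\maketitle

\section{Introduction}

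Let $I$ be the Brown--Comenetz spectrum, so that
$[X,I]=\Hom(\pi_0X,\QQ/\ZZ)$. Fix a prime $p$ and a height $n\geq 1$, and let
$M_nX$ be the fiber of $L_nX\to L_{n-1}X$. The $K(n)$-local Brown--Comenetz
dual of $X$ is $I_nX=F(M_nX,I)$. The dual $I_n$ of the sphere is invertible in
the $K(n)$-local category \cite[\S 10]{HS}, and our aim is to identify it.

We first fix some notation. Let $\Gamma$ be the Honda formal group of height $n$
over $\FF_{p^n}$ and let $E$ be its Lubin--Tate theory. Let $\SS_n$ be the
automorphism group of $\Gamma$, and put
$\GG_n=\SS_n\rtimes\Gal(\FF_{p^n}/\FF_p)$. A $p$-complete sphere $X$ with a
continuous action of $\GG_n$ gives an invertible $K(n)$-local spectrum
$(E\wedge X)^{h\GG_n}$. For example, let $S(1)$ be the $0$-sphere on which
$\GG_n$ acts through $\det:\GG_n\to\ZZ_p^\times$; this gives the determinant
sphere $\Sdet$ \cite{BBGS}. Gross and Hopkins \cite{HG,Str} computed the
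Morava module of $I_n$, and their result says that
\begin{equation}\label{GH}
I_n\simeq\Sigma^{n^2-n}\Sdet\wedge P_n .
\end{equation}
Here $P_n$ lies in the group $\kappa_n$ of exotic invertible spectra, those
whose Morava module is that of the sphere.

The factor $P_n$ has been known in only a few cases. If $2p-1>n^2$ and $p-1$
does not divide $n$, then $\kappa_n$ is trivial \cite{HMS}. At $n=1$ and $p=2$
the answer is classical. Goerss and Henn \cite{GH} settled the case $n=2$,
$p=3$: there $P_2$ is the unique exotic element with
$P_2\wedge V(1)\simeq\Sigma^{48}L_{K(2)}V(1)$. Later work detects $P_n$ on finite
subgroups of $\GG_n$. In this way it is shown to be non-trivial for $n=p-1$ in
\cite{BBS,BGHS} and is studied at $p=2$ in \cite{HLS}. At $n=p=2$, Beaudry,
Bobkova, Goerss, Henn, Pham and Stojanoska \cite{six} compute that $\kappa_2$
has order $2^9$ and that $P_2$ generates a quotient of order $8$. They point out
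that a direct description of $P_n$ is missing.

The corresponding question for Spanier--Whitehead duality has a uniform answer.
By Beaudry, Goerss, Hopkins and Stojanoska \cite{BGHS} and Clausen \cite{Cl2},
the dual of $E$ is $E\wedge S^{-\gg}$, where $S^\gg$ is the $p$-adic sphere of
the adjoint representation. We give an answer of the same kind for
Brown--Comenetz duality.

Let $M$ be the contravariant Dieudonn\'e module of $\Gamma$. It is a module
over $W(\FF_{p^n})$ rather than a $\ZZ_p$-representation. However, its Frobenius
makes it descend to a class in the $p$-completed algebraic $K$-theory of
$\ZZ_p$. Applying Clausen's $J$-homomorphism \cite{Cl1} to that class gives a
sphere $S^M$ of dimension $n$; see Definition \ref{SM}. We regard $S^M$ as an
invertible module over the spherical Witt vectors of $\FF_{p^n}$ with a
semilinear action of $\GG_n$, and form $E\wedge S^{-M}$ over that ring.

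\begin{thm}\label{main}
For every prime $p$ and every $n\geq1$ there is an equivalence
$I_nE\simeq E\wedge S^{-M}$ of $E$-modules with continuous $\GG_n$-action, and
\[
I_n\simeq (E\wedge S^{\gg}\wedge S^{-M})^{h\GG_n}.
\]
In particular $P_n$ is the twist of the $K(n)$-local sphere by
$\Sigma^{n-n^2}S^\gg\wedge S^{-M}\wedge S(1)^{-1}$.
\end{thm}

Thus $P_n$ always comes from a sphere with an action, by a profinite version
of the $J$-construction of \cite{six}. This includes the element of Goerss and
Henn and the remaining height $2$ case, $p=2$. The Frobenius of $M$ is an
essential part of the formula. At $n=1$ and $p=2$, the sphere of the underlying
character would give $I_1KO\simeq\Sigma KO$, whereas the true shift is $5$.

Theorem \ref{main} turns questions about $P_n$ into questions about the image of
$J$. We use this to replace the quadratic bound on $p$ above by a linear one.

\begin{thm}\label{linear}
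If $p>2n$, then $I_n\simeq\Sigma^{n^2-n}\Sdet$.
\end{thm}

We do not decide whether this bound is sharp for large $n$. Nor do we express
our formula at $n=p=2$ in terms of the generators of $\kappa_2$ found in
\cite{six}.

The proof of Theorem \ref{main} passes to a large height $N$. Both $I_nE$ and
$S^M$ have analogues on the moduli stack of one-dimensional $p$-divisible groups
of height $N$, and we call their product $\cR_N$. Adding an \'etale summand to a
$p$-divisible group changes the two factors by inverse spheres
(Proposition \ref{etale}). So $\cR_N$ contains the information we want about
height $n$. Next we pass to the stack on which the $K$-theory class of the
Dieudonn\'e module is trivialized. In a range growing with $N$, this stack has
the cohomology of the moduli stack of \emph{all} formal groups
(Proposition \ref{vanish}). The obstructions to trivializing $\cR_N$ on it
therefore lie in the $(-1)$-stem of the Adams--Novikov $E_2$-term, which is zero.
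The two theorems are proved in Sections \ref{sec:main} and \ref{sec:linear}.

We rely throughout on Lurie's deformation theory \cite{L2}. The link between
\'etale summands and cochains on classifying spaces of tori goes back to Lurie
and to Stapleton \cite{Sta}. For another recent use of $p$-divisible groups to
compare heights, see \cite{BMR}.

\section{Background}

Spectra and smash products are implicitly $p$-completed, and we work with
$\infty$-categories. Rings and profinite sets have cardinality below a fixed
uncountable strong limit cardinal. Put $k=\overline{\FF}_p$. For a perfect
$\FF_p$-algebra $Q$, let $\Lambda(Q)$ be its ring of spherical Witt vectors
\cite[Example 5.2.7]{L2}. We write $\sigma$ for the Frobenius of $Q$, $W(Q)$ or
$\Lambda(Q)$. For a profinite set $S=\lim S_i$, we write $C(S,X)$ for the
completed colimit of the $X^{S_i}$.

\subsection{Descent}\label{descent}
Let $\Ebar$ and $\Gbar$ be the variants of $E$ and $\GG_n$ over $k$. An
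extremally disconnected set $S$ with a map to the condensed space $B\Gbar$
determines a ring $Q\cong C(S,k)$ with a formal group of height $n$. Its
Lubin--Tate theory is $C(S,\Ebar)$. By Galois descent \cite{DH,Mat}, an
invertible $K(n)$-local spectrum is the same thing as a compatible family of
invertible modules over these rings, and it is recovered by taking global
sections. The same holds for $B\GG_n$ and $E$; this is the meaning of continuity
in Theorem \ref{main}. The descent spectral sequence is the $K(n)$-local
Adams--Novikov spectral sequence, which has a horizontal vanishing line at a
finite page.

\subsection{Sheaves}
Let $\cT$ be the $\infty$-topos of fpqc hypersheaves on affine
$\FF_p$-schemes. Let $X$ be a bounded below spectrum whose homotopy groups are
finitely generated over $\ZZ_p$. Then
\[
\underline X(R)=(X\wedge\Lambda(R_\perf))^{h\sigma}
\]
is a hypersheaf. If $\sigma-1$ is onto on $R$, which can be arranged by an
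ind-\'etale cover, then $\underline X(R)=C(\pi_0\Spec R,X)$. So the homotopy
sheaves of $\underline X$ are the profinite groups $\pi_iX$.

Let $\KK$ be the object of $\cT$, or the condensed space, obtained in this way
from $\Omega^\infty\tau_{\geq1}K(\ZZ_p)$. By \cite{HM} the trace identifies
$\tau_{\geq1}K(\ZZ_p)$ with $\tau_{\geq1}\TC(\ZZ_p)$, and the homotopy groups
are finitely generated over $\ZZ_p$. The group $\pi_1\KK$ is the pro-$p$ part of
$\ZZ_p^\times$. Induction on the Postnikov tower shows that $\KK$ has the same
mod $p$ cohomology as its underlying space, hence as the discrete group
$\GL_\infty(\ZZ_p)$.

\subsection{The $J$-homomorphism}
By a lattice we mean a finitely generated free $\ZZ_p$-module $T$. Regard the
$p$-complete torus $BT$ as a group and put
\begin{equation}\label{ST}
S^T=(\Sigma^\infty_+BT)^{hBT}.
\end{equation}
This is a sphere of dimension $\operatorname{rank}T$ with homology $\det T$,
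and it is the dualizing sphere of the torus \cite{Rog}. The functor $T\mapsto S^T$ is
symmetric monoidal. So it extends to a map $J$ from the uncompleted spectrum
$K(\ZZ_p)$ to $\pic(S^0)$; compare \cite{Cl1,Cl2}.

The spectrum $\tau_{\geq1}\pic(S^0)$ is the product of a $p$-complete spectrum
and $\Sigma\FF_p^\times$. Hence in virtual rank zero, $J$ is the product of a map
$J_p$ defined on the $p$-completion and the Teichm\"uller character of the
determinant. Apply $C(\pi_0\Spec Q,-)$ to $J_p$ and use flat descent for modules
over $\Lambda(Q)$. This gives an additive map, natural in $Q$,
\[
J_p:\KK(Q)\longrightarrow\{\text{invertible $\Lambda(Q)$-modules}\}.
\]

\subsection{Moduli of $p$-divisible groups}\label{moduli}
Let $\cX_N\in\cT$ be the stack of $p$-divisible groups of dimension $1$ and
height $N$. Let $\cM$ be the stack of one-dimensional formal groups, with its
line bundle $\omega$. Formal completion gives a map $\cX_N\to\cM$.

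There is a smooth affine $\FF_p$-scheme $U=\Spec R$ with a group
$G_U\in\cX_N(U)$ having two properties: $G_U$ is a universal deformation at each
closed point, and its formal part takes every height $1,\dots,N$. One can take
an affine cover of a simple Shimura variety \cite[III.4, V.4]{HT}. We may assume
that $U$ has \'etale coordinates $t_1,\dots,t_{N-1}$ and that $\omega$ is trivial
on $U$.

The map $U\to\cX_N$ is formally \'etale. Its composites with the maps to the
stacks of truncated groups are affine, smooth and surjective
\cite[Th\'eor\`eme 4.4]{Ill}, so it is faithfully flat. By Lubin--Tate theory,
for $h<N$ the ring $R/(v_1,\dots,v_{h-1})$ is regular and $v_h$ is a non-zero
divisor in it.

\begin{lem}\label{perfect}
If $Q$ is perfect and $\Spec Q\to\cX_N$ is any map, then
$\Spec Q\times_{\cX_N}U$ is a perfect affine scheme.
\end{lem}

\begin{proof}
Its ring of functions is a filtered colimit of smooth $Q$-algebras, so Frobenius
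is injective on it. It is formally \'etale over $Q$, so every function satisfies
$df=0$ at some finite stage. By the Cartier isomorphism, $f$ is a $p$th power
at that stage.
\end{proof}

\section{The construction of $S^M$}

Let $Q$ be perfect and let $d$ be $0$ or $1$. A \emph{crystal of degree $d$} is a
finite projective $W(Q)$-module $M$ with an injection $\varphi:\sigma^*M\to M$
whose cokernel $\ell$ is a projective $Q$-module of rank $d$. The contravariant
Dieudonn\'e module $M(G)$ of a $d$-dimensional $p$-divisible group is an
example. For a lattice $T$ with dual $T^*$ we have
$M(T\otimes\QQ_p/\ZZ_p)=T^*\otimes W(Q)$.

\begin{lem}\label{lang}
The hypersheaf associated to $R\mapsto\TC(W(R_\perf))^{h\sigma}$ is
$\underline{\TC(\ZZ_p)}$.
\end{lem}

\begin{proof}
We have $\THH(W(Q))\simeq\THH(\ZZ_p)\wedge\Lambda(Q)$. If $\sigma-1$ is onto on
$Q$, the map of cyclotomic spectra $\THH(W(Q^\sigma))\to\THH(W(Q))^{h\sigma}$ is
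therefore an equivalence. Now $Q^\sigma=C(\pi_0\Spec Q,\FF_p)$, and $\TC/p$
commutes with filtered colimits of rings \cite{CMM}. So the natural map
$C(\pi_0\Spec Q,\TC(\ZZ_p))\to\TC(W(Q))^{h\sigma}$ is an equivalence for these
$Q$, which form a basis.
\end{proof}

Let $M$ be a crystal of rank $N$ and degree $d$, and let
$i_*:\TC(Q)\to\TC(W(Q))$ be the transfer. The spectrum $\TC(Q)$ is the fiber of
$\sigma-1$ on $W(Q)$, so $\Omega^\infty\TC(Q)$ is discrete. Hence there is a
unique path $[\ell]\simeq d[Q]$. The sequence $0\to W(Q)\xrightarrow{p}W(Q)\to
Q\to0$ gives a path $i_*[Q]\simeq0$. Using $\varphi$ for the first step, we
obtain a natural path
\begin{equation}\label{path}
[M]\simeq\sigma^*[M]+i_*[\ell]\simeq\sigma^*[M]+d\cdot i_*[Q]\simeq\sigma^*[M]
\end{equation}
in $\Omega^\infty\TC(W(Q))$. This makes $[M]$ a homotopy fixed point of $\sigma$.
By Lemma \ref{lang}, $[M]-N$ then defines a point
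\[
\theta(M)\in\KK(Q).
\]

The map $p^{-d}\det\varphi$ is an isomorphism. The generators of $\det M/p$ that
it fixes form an $\FF_p^\times$-torsor over $Q$. Let $\epsilon(M)$ be the
invertible $\Lambda(Q)$-module associated to this torsor by the Teichm\"uller
character.

\begin{defn}\label{SM}
The sphere of $M$ is the invertible $\Lambda(Q)$-module
\[
S^M=\Sigma^NJ_p(\theta(M))\wedge_{\Lambda(Q)}\epsilon(M).
\]
\end{defn}

This is natural in $(Q,M)$. Evaluating it on the Dieudonn\'e module of $\Gamma$
over the rings $C(\GG_n^{\,\bullet},\FF_{p^n})$ gives the equivariant sphere of
Theorem \ref{main}.

\begin{lem}\label{props}
\begin{enumerate}
\item If $M'$ has degree $0$, there are natural equivalences
$\theta(M\oplus M')\simeq\theta(M)+\theta(M')$ and
$S^{M\oplus M'}\simeq S^M\wedge S^{M'}$.
\item For a lattice $T$ of rank $m$ we have $\theta(T\otimes W(Q))=[T]-m$ and
$S^{T\otimes W(Q)}\simeq S^T\wedge\Lambda(Q)$, naturally in $T$.
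\item Over $k$, an automorphism $g$ of $(M,\varphi)$ acts on $S^M$ with degree
$\det g$.
\end{enumerate}
\end{lem}

\begin{proof}
In degree $0$ the path \eqref{path} is the one given by the isomorphism
$\varphi$. This gives (1) and (2). For (3), note that $\pi_1\KK$ injects into
$\pi_1\TC(W(k))$, which is the pro-$p$ part of $W(k)^\times$. There the loop
defined by $g$ is the class of $\det g$. The factor $\epsilon(M)$ supplies the
part of $\det g$ of order prime to $p$.
\end{proof}

For $G\in\cX_N(R')$ put $\theta(G)=\theta(M(G_{R'_\perf}))$. This defines a map
$\theta:\cX_N\to\KK$ in $\cT$. Let
\[
\cF_N=\cX_N\times_{\KK}\ast
\]
be its fiber. In the same way, $T\mapsto\theta(T\otimes\QQ_p/\ZZ_p)$ defines a
map $\theta_m:B\GL_m\to\KK$. Here and below $\GL_m$ is the profinite group
$\GL_m(\ZZ_p)$, and $\GL_m^\delta$ is the underlying discrete group.

\section{The dualizing module on the moduli of $p$-divisible groups}

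\subsection{Charts}
A \emph{chart} of height $N$ is a pair $c=(Q,G)$. Here $Q$ is a perfect ring,
complete with respect to a finitely generated ideal $\bb$, and
$G\in\cX_N(Q/\bb)$ is isomorphic to a pullback of $G_U$. We allow $\bb$ to be
replaced by any larger finitely generated ideal of definition. A morphism
$c'\to c$ is a continuous map $Q\to Q'$ together with an isomorphism between the
two groups modulo some such ideal.

\begin{prop}\label{charts}
There is a presheaf $c\mapsto E(c)$ of even periodic complete adic
$\mathbb{E}_\infty$-algebras over $\Lambda(Q)$, with
\[
\pi_0E(c)\cong W(Q)[[x_1,\dots,x_{N-1}]],\qquad \pi_{2t}E(c)=\omega^t.
\]
It has the following universal property. A continuous map from $E(c)$ to an even
periodic complete adic ring $B$ is the same as an oriented $p$-divisible group
$\bG$ over $B$, together with a continuous map $Q\to\pi_0B/\mathfrak c$ and an
isomorphism $G\cong\bG$ over $\pi_0B/\mathfrak c$. Here $\mathfrak c$ is a
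finitely generated ideal of definition, and may be enlarged.
\end{prop}

\begin{proof}
By \cite[Theorems 3.1.15 and 6.0.3]{L2}, the oriented deformation ring $A$ of
$(R,G_U)$ has this universal property with $R$ in place of $Q$. It is even
periodic, and $\pi_0A$ is the classical deformation ring. Since $G_U$ is
universal at every closed point, $\pi_0A$ is a flat lift of $R$.

Choose a map $R\to Q/\bb$ inducing $G$. As $R$ is smooth and $Q$ is complete, it
lifts to a map $R\to Q$, say $t_i\mapsto q_i$. Let $E(c)$ be the completion of
$\Lambda(Q)\wedge A$ along the kernel of the map from its $\pi_0$ to $Q/\bb$.
Continuous maps from $\Lambda(Q)$ to $B$ correspond to continuous maps
$Q\to\pi_0B/\mathfrak c$, so $E(c)$ has the universal property. It is therefore
functorial in $c$ and independent of the choices. Finally $\Lambda(Q)$ is
$p$-completely flat over the sphere. This gives the homotopy groups, with
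$x_i=t_i-[q_i]$.
\end{proof}

Put $V(c)=\Spf(\pi_0E(c)/p)$. It is a formal scheme over $\cX_N$, and it has the
classical version of the same universal property. In particular $c\mapsto V(c)$
is fully faithful into $\cT_{/\cX_N}$. For $Y=\cX_N$ or $Y=\cF_N$, let $\cC(Y)$
be the category of charts $c$ equipped with a lift of $V(c)\to\cX_N$ to $Y$.

\begin{lem}\label{basis}
The object $Y$ is the colimit of the $V(c)$ over $\cC(Y)$. Hence line bundles
on $Y$, and their cohomology, are given by limits over $\cC(Y)$.
\end{lem}

\begin{proof}
The $V(c)$ cover $\cX_N$, because $\Spec R_\perf$ does. They are closed under
fiber products, which are given by completed tensor products of the perfect
rings. They are also closed under products over $\cX_N$. To see this, lift $c$
and $c'$ to maps $\Spec Q\to U$ and $\Spec Q'\to U$. The scheme
$(\Spec Q\times_{\cX_N}U)\times\Spec Q'$ is perfect by Lemma \ref{perfect}.
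Complete it along $\bb$, $\bb'$ and the finitely many equations of the graph of
$\Spec Q'\to U$. Since $U\to\cX_N$ is formally \'etale, the resulting chart
represents $V(c)\times_{\cX_N}V(c')$.

Pro-\'etale extensions of charts are again charts. It follows that
$c\mapsto V(c)$ extends to a left exact, colimit preserving functor $u$ from
pro-\'etale hypersheaves on charts to $\cT_{/\cX_N}$. In particular $u$ takes
the final object to $\cX_N$. The sheaf $c\mapsto\KK(V(c))$ has as homotopy
sheaves the profinite groups $\pi_i\KK$, so $u$ takes it to $\cX_N\times\KK$. By
left exactness, $u$ takes the sheaf of lifts to $\cF_N$ to $\cF_N$. Every sheaf is
the colimit of the representable sheaves over it, which proves the first claim.
For the second, line bundles on an affine formal scheme have no higher
cohomology.
\end{proof}

The map $\sigma-1$ is bijective on the topologically nilpotent elements of $Q$,
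so $\KK(Q)=\KK(Q/\bb)$. Also $Q$ and $Q/\bb$ have the same finite \'etale covers.
Thus Definition \ref{SM} gives an invertible $\Lambda(Q)$-module $S^{M(G)}$,
natural in the chart $(Q,G)$.

\subsection{The dualizing module}
Let $\II$ be the $p$-completion of $I$. Let $C(c)$ be the $(p,\bb)$-completion of
the local cohomology spectrum $\Gamma_{(x)}E(c)$. The cofiber of $C(c)\to E(c)$
is the localization of $E(c)$ onto the $(p,\bb)$-complete modules that vanish
modulo $(x)$. This class of modules depends only on the topologies of $Q$ and
$E(c)$. It is preserved by restriction of scalars along maps of charts, since
the coordinates $x_i$ can be chosen compatibly for any one map. So $C$ is a
presheaf of $E$-modules.

With compatible coordinates we also see that $C(c')$ is the completion of
$C(c)\wedge_{\Lambda(Q)}\Lambda(Q')$. The internal function object from $C$ to
$\II\wedge\Lambda$ is therefore a presheaf of $E$-modules with values
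\[
\cD(c)=F_{\Lambda(Q)}\big(C(c),\II\wedge\Lambda(Q)\big).
\]

\begin{prop}\label{dual}
The $E(c)$-module $\cD(c)$ is free on a generator of degree $N$, and its
formation commutes with base change in $c$.
\end{prop}

\begin{proof}
The spectrum $\II\wedge\Lambda(Q)$ is $\bb$-complete and has homotopy in degrees
at most $1$. Since $H\ZZ$ is of finite type,
\[
F_{\Lambda(Q)}(HW(Q),\II\wedge\Lambda(Q))\simeq F(H\ZZ,\II)\wedge\Lambda(Q)
\simeq\Sigma HW(Q).
\]
The homotopy groups of $\Gamma_{(x)}E(c)$ are the free $W(Q)$-modules
$\Sigma^{1-N}\pi_*E(c)/(x^\infty)$. Its Postnikov filtration now gives
\[
\pi_j\cD(c)\cong\Hom_{W(Q)}(\pi_{1-j}\Gamma_{(x)}E(c),W(Q)).
\]
This is free over $\pi_*E(c)$ on the functional that takes the coefficient of
$(x_1\cdots x_{N-1})^{-1}$, which has degree $N$. That generator is preserved by
base change in compatible coordinates.
\end{proof}

We can now define the main object of the proof:
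\[
\cR_N(c)=\cD(c)\wedge_{\Lambda(Q)}S^{M(G)}.
\]
It is a compatible family of invertible $E(c)$-modules with even homotopy groups.

\subsection{Adding an \'etale summand}
Let $c=(Q,\Gamma)$ be the height $n$ chart given by an extremally disconnected
set over $B\Gbar$, as in \S\ref{descent}. Let $T$ be a lattice of rank $m=N-n$,
and put $c_T=(Q,\Gamma\oplus T\otimes\QQ_p/\ZZ_p)$. This is a chart because its
group is isomorphic to one defined over $k$. The split deformation defines a map
$i:E(c_T)\to E(c)$.

The same applies when $T$ varies continuously. Thus $i^*\cR_N$ is a family of
invertible $E(c)$-modules over $B\Gbar\times B\GL_m$.

\begin{prop}\label{etale}
Over $B\Gbar\times B\GL_m^\delta$ there is an equivalence
$i^*\cR_N\simeq\cR_n$.
\end{prop}

\begin{proof}
Write $B=E(c)$ and $B'=E(c_T)$, and let $\bG$ be the oriented group over $B$. All
maps below are natural in $c$ and $T$. The orientation is a map
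$\Sigma\QQ_p/\ZZ_p\to\bG(B)$ \cite[\S2]{L3}. It gives a homomorphism
\[
\TT:=BT^*=\Map(T\otimes\QQ_p/\ZZ_p,\Sigma\QQ_p/\ZZ_p)\longrightarrow
\Map(T\otimes\QQ_p/\ZZ_p,\bG).
\]
So $\TT$ acts on $\bG\oplus T\otimes\QQ_p/\ZZ_p$ by unipotent automorphisms. The
action fixes $\bG$, and hence the orientation. As $\TT$ is connected, it also
fixes the identification of the special fiber. By Proposition \ref{charts} we
get a map $B\TT\to\Map(B',B)$, that is, a map $B'\to B^{B\TT}$.

This map is an equivalence. Indeed, by Serre--Tate theory a deformation of
$\Gamma\oplus T\otimes\QQ_p/\ZZ_p$ is a deformation of $\Gamma$ together with an
extension class, so $\Spf\pi_0B'=\Hom(T,\widehat\bG)$. The extension over
$B^{B\TT}$ is the one defined by the point of $\Hom(T,\widehat\bG)$ that the
orientation provides. For $T=\ZZ_p$ this point is the comparison map from the
Quillen formal group $\Spf B^0(\mathbb{CP}^\infty)$ to $\widehat\bG$, which is an
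isomorphism because $\bG$ is oriented \cite[Proposition 4.3.23]{L2}. The general
case follows by taking products.

Now $B$ is a perfect $B'$-module; put $i^!=F_{B'}(B,-)$. Perfect
$B^{B\TT}$-modules embed fully faithfully in $B$-modules with $\TT$-action. The
embedding sends $B'$ to $B$, and it sends $B$ to $B\wedge_{B'}B\simeq B^\TT$. By
\eqref{ST},
\[
i^!B'\simeq F_B(B^\TT,B)^{h\TT}\simeq(B\wedge\Sigma^\infty_+\TT)^{h\TT}
\simeq B\wedge S^{T^*}.
\]
On the other hand $C(c_T)\wedge_{B'}B\simeq C(c)$, so $i^!\cD(c_T)\simeq\cD(c)$.
As $\cD(c_T)$ is invertible, we also have
$i^!\cD(c_T)\simeq i^*\cD(c_T)\wedge_Bi^!B'$. Therefore
\[
i^*\cD(c_T)\simeq\cD(c)\wedge S^{-T^*}.
\]
By Lemma \ref{props}, the sphere of the Dieudonn\'e module of $c_T$ is
$S^{M(\Gamma)}\wedge S^{T^*}$. The two copies of $S^{T^*}$ cancel.
\end{proof}

We next describe the strata. For $1\le h\le N$ let $\cM_h\subset\cM$ be the locus
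of height exactly $h$, and let $\Gamma_h$ be a point of $\cM_h(k)$. A
$p$-divisible group with formal part $\Gamma_h$ is an extension of an \'etale
group by $\Gamma_h$ \cite[II.4.9]{Mes}, and the extension splits fpqc locally.
So, with $T=\ZZ_p^{N-h}$,
\begin{equation}\label{stratum}
\cX_N\times_{\cM}\Spec k\simeq B(H\rtimes\GL_{N-h}),\qquad
H=\Hom(T,T_p\Gamma_h).
\end{equation}
The Cartier dual of the group scheme $H$ is the $p$-divisible group
$T\otimes\Gamma_h^\vee$.

By Lemma \ref{basis}, $\pi_0\cR_N/p$ is a line bundle on $\cX_N$.

\begin{lem}\label{line}
If $N\geq3$, then $\pi_0\cR_N/p\cong\omega^j$ for some integer $j=j(N)$.
\end{lem}

\begin{proof}
Call the line bundle $\cL$. On \eqref{stratum} with $h=1$, it is given by a
character of $H\rtimes\GL_{N-1}$. The character is trivial on $H$, because
$T\otimes\QQ_p/\ZZ_p$ has no non-zero $\GL_{N-1}$-invariants. It is trivial on
$\GL_{N-1}$ by Proposition \ref{etale} with $n=1$. So where $v_1$ is invertible,
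$\cL$ is pulled back from $\cM_1=B\ZZ_p^\times$. There it is isomorphic to some
$\omega^{j_0}$.

Let $s$ be the resulting trivialization of $\cL\otimes\omega^{-j_0}$. On $U$ it
has an order along each component of the reduced divisor $v_1=0$. The generic
points of these components all have height $2$. So any two of them lie under a
common point of $U\times_{\cX_N}U$, and by flatness the orders all equal one
integer $e$. Then $sv_1^{-e}$ is a generator on all of $U$. It descends to
$\cX_N$, since $v_1$ is a non-zero divisor on $U\times_{\cX_N}U$.
\end{proof}

\section{The calculation of $H^*(\cF_N,\omega^t)$}

We use three classical results on general linear groups.

\begin{enumerate}
\item[(S1)] For a local ring, the homology of $\GL_m$ with coefficients in a
polynomial functor stabilizes. The stable range depends only on the homological
degree and the degree of the functor \cite[Theorem 5.6]{vdK}.
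\item[(S2)] For a commutative ring, the stable homology vanishes if the
polynomial functor vanishes on the zero module \cite[Theorem 4.2]{Bet}.
\item[(S3)] After $p$-completion, $K(\ZZ_p)\simeq\lim_eK(\ZZ/p^e)$
\cite{Pan,HM}.
\end{enumerate}

Let $Y_m$ be the fiber of $\theta_m:B\GL_m\to\KK$, and let $T$ be the standard
representation of $\GL_m$.

\begin{lem}\label{stable}
Fix $s$. If $m$ is large enough, the following hold in all degrees $i\leq s$.
\begin{enumerate}
\item The map $H^i(B\GL_m,\FF_p)\to H^i(B\GL_m^\delta,\FF_p)$ is an isomorphism
of finite groups.
\item The reduced cohomology $\widetilde H^i(Y_m,\FF_p)$ is zero.
\item $H^i(Y_m,\bigwedge^j(T/p)^{\oplus d})=0$ for $1\le j\leq s$ and all $d$.
\end{enumerate}
\end{lem}

\begin{proof}
The continuous cohomology of $\GL_m$ is the colimit over $e$ of the cohomology of
$\GL_m(\ZZ/p^e)$, and the range in (S1) does not depend on $e$. In that range the
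map in (1) is therefore
\[
\colim_eH^i(B\GL_\infty(\ZZ/p^e)^+,\FF_p)\longrightarrow
H^i(B\GL_\infty(\ZZ_p)^+,\FF_p).
\]
The positive $K$-groups of $\ZZ/p^e$ are finite. By (S3), the source is the
cohomology of the profinite space $\KK$, and we saw in \S2.2 that this agrees
with the target. This proves (1).

By Lemma \ref{props}(2), the restriction of $\theta_m$ to $B\GL_m^\delta$ is the
standard map, precomposed with $T\mapsto T^*$. So by (1), $\theta_m$ is an
isomorphism on mod $p$ cohomology in a range growing with $m$. The cohomology
groups of its fiber are smooth representations of the pro-$p$ group $\pi_1\KK$.
The lowest non-zero reduced group thus has non-zero invariants. These survive to
the cohomology of the cone of $C^*(\KK)\to C^*(B\GL_m)$, which proves (2).

The coefficient module in (3) is a sum of tensor products of exterior powers of
$T/p$, of total degree $j$. By (S1) and (S2) for the rings $\ZZ/p^e$, its
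continuous $\GL_m$-cohomology vanishes in the required range. Now use the
spectral sequence of $Y_m\to B\GL_m$. The fiber is $\Omega\KK$, and $\GL_m$ acts on
its cohomology smoothly through $\pi_1\KK$. So that cohomology is a union of
iterated extensions of trivial modules, and the $E_2$-term vanishes in the
required range.
\end{proof}

\begin{prop}\label{vanish}
Fix $s$. If $N$ is large enough, then
$H^i(\cM,\omega^t)\to H^i(\cF_N,\omega^t)$ is an isomorphism for all $i\leq s$
and all $t$.
\end{prop}

\begin{proof}
Let $\cM_{\geq h}$ be the closed substack $v_1=\dots=v_{h-1}=0$ of $\cM$. Write
$\cF_{\geq h}$ and $\cF_h$ for the pullbacks of $\cF_N$ to $\cM_{\geq h}$ and
$\cM_h$. Let $C_h(t)$ be the cone of
$R\Gamma(\cM_{\geq h},\omega^t)\to R\Gamma(\cF_{\geq h},\omega^t)$. Let
$C_h^\circ(t)$ be the corresponding cone for $\cF_h\to\cM_h$. We take $N>s+3$.

First we show that $H^iC_h^\circ(t)=0$ for $i\leq s$ and $h\le s+2$, once $N$ is
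large. By descent along $\Spec k\to\cM_h$, it suffices to show that
$\cF_h\times_{\cM_h}\Spec k$ has the $\cO$-cohomology of $\Spec k$ in degrees at
most $s$. Over a perfect ring the connected--\'etale sequence splits canonically.
So on \eqref{stratum} the map $\theta$ is the sum of $\theta_{N-h}$ and the
constant $\theta(\Gamma_h)$. Hence $\cF_h\times_{\cM_h}\Spec k$ fibers over
$Y_{N-h}$ with fiber $BH$. By Cartier duality,
\[
H^j(BH,\cO)=\colim_e\operatorname{Ext}^j_{\cO(T\otimes\Gamma_h^\vee[p^e])}(k,k)
=\textstyle\bigwedge^j(T\otimes\Lie\Gamma_h^\vee).
\]
The claim follows from parts (2) and (3) of Lemma \ref{stable}.

Next we assemble the strata. Locally on $\cX_N$, the map $\cF_N\to\cX_N$ is the
projection with fiber $\Omega\KK$. So the direct image of $\cO$ is locally
$\cO\otimes C^*(\Omega\KK,\FF_p)$. It is a coconnective quasi-coherent complex
with flat cohomology sheaves, and its formation commutes with base change.
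Compute cohomology with the \v Cech nerves of $U\to\cX_N$ and of the Lazard
ring over $\cM$. By the regularity noted in \S\ref{moduli}, for $h<N$ we get
exact triangles and localization formulas
\[
C_h(t-p^h+1)\xrightarrow{\;v_h\;}C_h(t)\longrightarrow C_{h+1}(t),
\qquad v_h^{-1}C_h=C_h^\circ .
\]

We claim that $H^iC_h(t)=0$ for $i\leq s+1-h$ and all $t$. This is clear for
$h=s+3$, because each $C_h(t)$ lies in degrees at least $-1$. Suppose it holds for
$h+1$, and let $i\leq s+1-h$. Then $v_h$ is injective on $H^iC_h$, so $H^iC_h$
embeds in $H^iC_h^\circ=0$. The case $h=1$ is the proposition.
\end{proof}

Let $\cL$ be a compatible family of invertible $E(c)$-modules with even homotopy
groups, on a category of charts $Y$. Say that $\cL$ is \emph{$a$-trivial} on $Y$ if
some class in $\pi_0\lim_Y\tau_{[0,a]}\cL$ maps to a generator of every
$\pi_0\cL(c)$. This property is preserved by pullback and by smash products.

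\begin{cor}\label{atriv}
Fix $a$. If $N$ is large enough, then $\Sigma^{2j(N)}\cR_N$ is $a$-trivial on
$\cC(\cF_N)$.
\end{cor}

\begin{proof}
Put $\cL=\Sigma^{2j(N)}\cR_N$. By Lemma \ref{line},
$\pi_{2t}\cL/p\cong\omega^t$. The group $H^i(\cM,\omega^t)$ is
$\operatorname{Ext}^{i,2t}_{MU_*MU}(MU_*,MU_*/p)$. It vanishes for $i>t$, by the
connectivity of the normalized cobar complex. By Lemma \ref{basis} and
Proposition \ref{vanish}, we get $\lim^{2t+1}\pi_{2t}\cL/p=0$ for $0\le 2t\leq a$.
The groups $\lim^{2t+1}\pi_{2t}\cL$ are derived $p$-complete, so they vanish too.

The case $t=0$ lets us lift the generator of $\pi_0\cL/p$ to a generator of
$\pi_0\cL$. The other groups contain the obstructions to lifting it up the
Postnikov tower to $\tau_{[0,a]}\cL$.
\end{proof}

\section{The Brown--Comenetz dual of the sphere}\label{sec:main}

By \S\ref{descent}, the restriction of $\cR_n$ to $B\Gbar$ defines an invertible
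$K(n)$-local spectrum.

\begin{thm}\label{trivial}
This spectrum is $L_{K(n)}S^0$. That is, $\cD\simeq\Ebar\wedge S^{-M}$ over
$B\Gbar$.
\end{thm}

\begin{proof}
We use the following observation twice. Suppose that $Y'\to Y$ is surjective on
points and is an isomorphism on $H^i(-,\pi_t\cL)$ for $i\leq a+1$ and
$0\le t\le a$. Then $\cL$ is $a$-trivial on $Y$ if it is $a$-trivial on $Y'$. This
follows from the Postnikov filtration.

Fix $a$, take $N$ large, and put $m=N-n$ and $j=j(N)$. Consider the condensed
space
\[
Z=(B\Gbar\times B\GL_m)\times_\KK\ast,
\]
formed using the map $\theta(\Gamma)+\theta_m$. By Lemma \ref{props}(1), an
extremally disconnected set over $Z$ gives an object $c_T$ of $\cC(\cF_N)$. So
$\Sigma^{2j}i^*\cR_N$ is $a$-trivial on $Z$, by Corollary \ref{atriv}.

By Proposition \ref{etale}, $\cR_n\wedge(i^*\cR_N)^{-1}$ is trivial over
$B\Gbar\times B\GL_m^\delta$. In particular its homotopy sheaves are
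$\pi_t\Ebar$, with trivial action of $\GL_m$. These sheaves are limits of finite
extensions of sheaves of discrete $\FF_p$-vector spaces. So Lemma \ref{stable}(1)
and the observation show that $\cR_n\wedge(i^*\cR_N)^{-1}$ is $a$-trivial on
$B\Gbar\times B\GL_m$, and hence on $Z$.

Multiplying, we find that $\Sigma^{2j}\cR_n$ is $a$-trivial on $Z$. The map
$Z\to B\Gbar$ is locally the projection with fiber $Y_m$. By
Lemma \ref{stable}(2) and the observation,
\begin{equation}\label{almost}
\Sigma^{2j}\cR_n\ \text{ is $a$-trivial on }B\Gbar .
\end{equation}

We now determine $j$. Enlarging $N$, we may assume that \eqref{almost} also holds
at height $1$, with the same $j$. At height $1$ the group $\ZZ_p^\times$ acts
trivially on $\pi_1\cD=\Hom_{W(k)}(\pi_0\Ebar,W(k))$. By Lemma \ref{props}(3), it
acts on $\pi_1S^M$ as it does on $M$, and therefore as it does on
$\omega=\pi_2\Ebar$. Thus it acts trivially on $\pi_0\cR_1$, and
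$\pi_0\Sigma^{2j}\cR_1$ is the representation $\omega^{-j}$. This has an invariant
generator only if $j=0$.

So $\cR_n$ is $a$-trivial on $B\Gbar$ for every $a$. Take $a$ beyond the
horizontal vanishing line. Then an invariant generator of $\pi_0\cR_n$ is a
permanent cycle in the Adams--Novikov spectral sequence. The map from
$L_{K(n)}S^0$ that it detects is an equivalence.
\end{proof}

It remains to compare $\cD$ with $I_n$. The definition of $\cD$ applies verbatim
over $\FF_{p^n}$ and is compatible with extension to $k$. So Theorem
\ref{trivial} gives $\cD\simeq E\wedge S^{-M}$ over $B\GG_n$. The ring
$\Lambda(\FF_{p^n})$ is finite \'etale over the sphere, and its trace identifies
$\cD$ with the internal function object $\underline F(M_nE,\II)$ on $B\GG_n$. This
is $I_nE$ with its continuous action.

The next result is the Brown--Comenetz form of the duality of \cite{BGHS,Cl2}.

\begin{prop}\label{poincare}
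There is an equivalence $I_n\simeq(I_nE\wedge S^\gg)^{h\GG_n}$.
\end{prop}

\begin{proof}
Let $f:B\GG_n\to\ast$. Clausen's theorem \cite{Cl2} states that $f$ is smooth for
sheaves of $p$-complete spectra, with $f^!X=S^\gg\wedge f^*X$. The diagonal of $f$
is proper, so there is a natural map $f_!\to f_*$. It is an equivalence on
objects coinduced from the trivial group, and hence on the thick subcategory
they generate.

Let $V$ be a finite complex of type $n$. By the Hopkins--Ravenel theorem,
$L_{K(n)}S^0$ lies in the thick ideal generated by $E$. So $E\wedge V$ lies in
the thick subcategory just described, and $f_!(E\wedge V)\simeq L_{K(n)}V$. By
adjunction,
\[
F(L_{K(n)}V,I)\simeq f_*\underline F(E\wedge V,S^\gg\wedge\II)
\simeq DV\wedge(I_nE\wedge S^\gg)^{h\GG_n},
\]
naturally in $V$. By \cite[Proposition 7.10]{HS} there is a sequence of such
complexes $V_j$ with $M_nS^0=\colim L_nV_j$ and with $X=\lim DV_j\wedge X$ for
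every $K(n)$-local $X$. Take the limit over $j$.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{trivial}, Proposition
\ref{poincare} and \eqref{GH}.

\section{The exotic factor for $p>2n$}\label{sec:linear}

In this section $p>2n$, and we prove Theorem \ref{linear}. The group $\SS_n$
then has $p$-cohomological dimension $n^2$. Let $\delta=\det^{-1}$ be the
character by which it acts on $\det M$. For a continuous representation of $\SS_n$
on a lattice $T$, write $\theta(T)$ for $\theta(T\otimes W(k))$. Consider the two
classes
\[
z_1=\theta(M)-\theta(\delta),\qquad z_2=\theta(\gg)
\]
in $[B\SS_n,\KK]$. Both have trivial determinant, so we may regard them as
elements of $[B\SS_n,\tau_{\geq2}K(\ZZ_p)]$. We will show that $J_p$ kills them.

Let $\cK$ be $p$-complete periodic \'etale $K$-theory of schemes over $\QQ_p$. It
is the form of $KU$ with homotopy sheaves $\pi_{2j}=\ZZ_p(j)$. On a $p$-adic field
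it agrees with $K(1)$-local $K$-theory \cite{Tho}, and
$\tau_{\geq2}K(\ZZ_p)\simeq\tau_{\geq2}\cK(\QQ_p)$ \cite{HM2}. The Adams
operations of the Teichm\"uller units split $\cK$ multiplicatively into summands
$\cK_i$ of weight $i\in\ZZ/(p-1)$.

\begin{lem}\label{weights}
The components of $z_1$ and $z_2$ of weights $0$ and $1$ are zero.
\end{lem}

\begin{proof}
Let $L=W(\FF_{p^n})[1/p]$, and let $\mathcal A$ be the ring $[B\SS_n,\cK(L)]$. The
map $[B\SS_n,\tau_{\geq2}K(\ZZ_p)]\to\mathcal A$ preserves weights. It is
injective, because $B\SS_n$ is connected and $[L:\QQ_p]$ is prime to $p$. So we may
compute in $\mathcal A$.

By the Gabber--Fujiwara theorem \cite[Theorem 6.11]{BM}, $\mathcal A$ is also
$\pi_0\cK$ of the simplicial scheme $\Spec C(\SS_n^{\,\bullet},L)$. Thus the
$n$-dimensional representation $M[1/p]$ over $L$ has a class $\xi\in\mathcal A$,
and the splitting principle applies to it.

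Galois descent for $L$ gives a multiplicative filtration
$\mathcal A\supset\mathcal A^1\supset\mathcal A^2\supset\mathcal A^3=0$. The Galois
group acts on $KU$ through the cyclotomic character, which is onto because $L$ is
unramified. Hence $\mathcal A/\mathcal A^1$, which embeds in an $H^0$, has weight
$0$. By local duality $\mathcal A^2$, which is a quotient of an $H^2$, has weight
$1$.

Choose a coordinate $y$ of weight $1$ on the multiplicative formal group of
$\cK$. Let $y_1,\dots,y_n$ be the Chern roots of $M[1/p]$, with elementary
symmetric functions $c_1,\dots,c_n\in\mathcal A$. The class $c_r$ has weight $r$,
and $0<r<p-1$, so $c_r\in\mathcal A^1$. Therefore any product of three Chern
classes is zero. It follows that every homogeneous symmetric polynomial in the
$y_r$ of degree greater than $2n$ vanishes. Also $\xi-n\in\mathcal A^1$.

We now identify the images of $z_1$ and $z_2$. For the rings $Q=C(S,k)$ the trace
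$K(W(Q))\to\TC(W(Q))$ is an equivalence \cite{HM,CMM}. So we may read
\eqref{path} in $K$-theory and invert $p$. It becomes the path given by the
isomorphism $\varphi$, corrected by the loop $-\{p\}$. For the Honda group,
$\varphi^n$ is $p$ times the descent datum to $\FF_{p^n}$. Hence $\theta(M)$ maps to
\[
(\xi-n)\pm\partial\{p\}\cdot(\xi-n),
\]
where $\partial$ is the boundary map for the fixed points of $\sigma^n$. The class
$\partial\{p\}\in\pi_0\cK(L)$ has rank zero, so it lies in $H^2(L,\ZZ_p(1))$ and
maps into $\mathcal A^2$. The second term is therefore zero. Since
$\gg\otimes L\cong\operatorname{End}(M[1/p])$, we conclude that
\[
z_1=\xi-\det\xi-(n-1),\qquad z_2=\xi\,\xi^*-n^2 .
\]

Both are symmetric power series in the $y_r$ with no constant or linear term. So
each is a sum of homogeneous terms of degrees $2,\dots,2n$, and the term of degree
$d$ has weight $d$. Since $2n\leq p-1$, none of these has weight $1$. One has
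weight $0$ only when $d=2n=p-1$. That term is a multiple of
$c_n^2\in\mathcal A^2$, so it also has weight $1$, and it vanishes.
\end{proof}

\begin{lem}\label{Jnull}
For $2\leq i\leq p-2$, the map
$J_p:\tau_{\geq2}\cK_i(\QQ_p)\to\tau_{[2,n^2]}\pic(S^0)$ is null.
\end{lem}

\begin{proof}
Degrees are taken modulo $2(p-1)$. Since $n^2<2p(p-1)-2$, the homotopy of the
target consists of copies of $\ZZ/p$ from the image of $J$, all in degree $0$. The
homotopy groups of the source are the groups $H^1(\QQ_p,\ZZ_p(j))\cong\ZZ_p$ with
$j\equiv i$, and they lie in degree $2i-1$. Below dimension $2p^2-1$, the mod $p$
cohomology of $H\ZZ_p$ lies in degrees $0$ and $1$. So in our range the cohomology
of the source lies in degrees $2i-1$ and $2i$. Neither is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
As $\SS_n$ has cohomological dimension $n^2$, Lemmas \ref{weights} and
\ref{Jnull} show that $J_p(z_1)$ and $J_p(z_2)$ are trivial $\SS_n$-spheres.

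The adjoint sphere $S^\gg$ is pulled back from the continuous version of
\eqref{ST}. On $B\GL_m^\delta$, that sphere agrees with the sphere of the crystal
$T\otimes W(k)$, by Lemma \ref{props}(2). By Lemma \ref{stable}(1), the two agree
on $B\GL_m$ in any given finite range when $m$ is large. After adding a trivial
summand to $\gg$, we get $S^\gg\simeq\Sigma^{n^2}J_p(z_2)\simeq S^{n^2}$ over
$\SS_n$.

Similarly $S^M\simeq\Sigma^{n-1}S^\delta$ over $\SS_n$. The sphere $S^\delta$ is
pulled back from $\ZZ_p^\times$, which has $p$-cohomological dimension $1$. It is
therefore determined by its homology, and $S^\delta\simeq\Sigma S(1)^{-1}$.

By Theorem \ref{main}, $P_n$ becomes trivial over
$\Ebar{}^{h\SS_n}=L_{K(n)}\Lambda(k)$. Let $\iota$ be a $\GG_n$-invariant
generator of $E_0P_n$. We obtain a map $S^0\to L_{K(n)}(P_n\wedge\Lambda(k))$
realizing $w\iota$ for some $w\in W(k)^\times$. The spectrum $\Lambda(k)$ is a
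completed wedge of spheres, so there is a map $\Lambda(k)\to S^0$ sending $w$ to
$1$. The composite $S^0\to P_n$ realizes $\iota$, and so is a $K(n)$-local
equivalence.
\end{proof}

\end{document}
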